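# Power bounded operators without invariant subspaces, and the converse of the Brown–Chevreau–Pearcy theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a power bounded Hilbert space operator whose spectrum is the unit circle, or the closed unit disc, and which has no nontrivial invariant subspace. Its powers tend strongly to zero, yet no nontrivial weak orbit decays at a rate prescribed in advance. We also determine all spectra of operators, of power bounded operators, and of contractions without invariant subspaces. For contractions, the only spectra that force an invariant subspace are the disconnected ones and those containing the unit circle.

## 1. Introduction

An operator on a separable infinite-dimensional complex Hilbert space is *transitive* if it has no closed invariant subspace other than $\{0\}$ and the whole space. Let $\mathbb D$ be the open unit disc and $\mathbb T$ its boundary.

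### Known results

Brown, Chevreau and Pearcy [3] proved that a contraction $T$ with $\mathbb T\subset\sigma(T)$ is not transitive. Ambrozie and Müller [1] extended this to polynomially bounded operators. Müller and Tomilov [11] recently deduced the same conclusion when $\sigma(T)$ contains the boundary of the numerical range.

For power bounded operators there are weaker substitutes. Müller [9] found a nontrivial closed invariant cone when the spectral radius is one. Müller and Tomilov [10, Theorem 1.2] considered operators with $T^j\to0$ weakly and $\mathbb T\subset\sigma(T)$. For each strict contraction and each $\varepsilon>0$, they found a subspace $L$ and a unitarily equivalent copy $C\in B(L)$ of that contraction such that the compressions $(T^j)_L$ satisfy
$$\sup_{j\ge1}\|(T^j)_L-C^j\|\le\varepsilon,\qquad \|(T^j)_L-C^j\|\to0. \tag{1.1}$$
Exact equality for all $j$ would give an invariant subspace.

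Two questions underlie this work. Does the Brown–Chevreau–Pearcy theorem hold for power bounded operators? For contractions, can the circle be replaced by an arc, or by the assumption that the spectral radius is one?

In December 2026, Claude (Anthropic) [5] constructed a transitive operator on Hilbert space; see also the accounts in [4, 8]. Quasinilpotent versions appear in [4, 12]. The examples in [2] whose spectrum is a point of $\mathbb T$ have unbounded orbits. In every example known to me whose spectrum has been determined, that spectrum is a single point. To my knowledge, both questions remained open.

### New results

Both questions have negative answers.

**Theorem A.** *Let $X$ be compact and connected, with $\mathbb T\subset X\subset\overline{\mathbb D}$. Let $M>1$, and let $(a_j)_{j\ge0}$ be positive numbers tending to $0$. There is an operator $T$ on $\ell^2$ such that:*

1. *$\sigma(T)=X$, $\sup_j\|T^j\|\le M$, and $T^j\to0$ and $T^{*j}\to0$ strongly;*
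2. *for all nonzero vectors $\xi,\eta$,*
$$\limsup_{j\to\infty}\frac{|\langle T^j\xi,\eta\rangle|}{a_j}=\infty,$$
*and the functional $p\mapsto\langle p(T)\xi,\eta\rangle$ on polynomials is unbounded for the supremum norm on $\mathbb T$.*

*In particular, $T$ is transitive. If $X=\mathbb T$, one can also have $\|T^{-1}\|\le M$, so that $T$ is within $M-1$ of a unitary operator.*

**Theorem B.** *A nonempty compact set $X\subset\mathbb C$ is the spectrum of*

- *(a) a transitive operator if and only if $X$ is connected;*
- *(b) a transitive power bounded operator if and only if $X$ is connected and $X\subset\overline{\mathbb D}$;*
- *(c) a transitive contraction if and only if $X$ is connected, $X\subset\overline{\mathbb D}$ and $\mathbb T\not\subset X$.*

*Part (c) also holds with "polynomially bounded operator" in place of "contraction".*

It follows that (1.1) can be made neither exact nor quantitative.

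**Corollary C.** *For each positive sequence $a_j\to0$ there is $T\in B(\ell^2)$, with $\sigma(T)=\mathbb T$ and $T^j\to0$ strongly, which has the following properties.*

1. *No nonzero proper closed subspace $L$ satisfies $(T^j)_L=(T_L)^j$ for all $j$.*
2. *No strict contraction $C$ on a nonzero closed subspace $L$ satisfies $\|(T^j)_L-C^j\|=O(a_j)$.*

*Proof.* Apply Theorem A to the sequence $a_j+1/(j+1)$. A subspace as in (1) is the orthogonal difference of two invariant subspaces, by Sarason's lemma. For (2), take a unit vector $\xi\in L$ and use $|\langle T^j\xi,\xi\rangle|\le\|(T^j)_L-C^j\|+\|C\|^j$. ∎

### Method and credit

The construction in [5] separates pairs of vectors by polynomials $p$ for which $\|p(T)\|$ is uniformly bounded. These polynomials come from nilpotent matrices and are uncontrolled away from $0$. Since $\|p(T)\|\ge\sup_{\sigma(T)}|p|$, prescribing the spectrum requires polynomials that are controlled on $X$.

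Our main tool, Proposition 6.2, supplies them. After a matrix is suitably enlarged, any nilpotent commuting with it is approximately the value of a polynomial that is arbitrarily small on $X$. When $\mathbb T\subset X$, this rests on an annulus version of the operator of Foguel and Lebow [6].

Lemmas 6.1 and 7.1 and the averaging argument in Section 8 are due to [5]. I have adapted their presentation from [4, 8] and include full proofs. Apart from textbook facts, the only result used without proof is the theorem of [1, 3] quoted above, which gives the necessity in Theorem B(c).

## 2. Notation

Write $\|f\|_E=\sup_E|f|$, and let $\|p\|_1$ be the sum of the moduli of the coefficients $\hat p(j)$. Put
$$\nu(S)=\sup_{j\ge1}\|S^j\|.$$
If $\|S^m\|<1$, then $\nu(S)=\max_{1\le j\le m}\|S^j\|$. Hence $\nu$ is norm continuous at operators of spectral radius less than one.

### Blocks

Let $J_D$ be the shift $e_0\mapsto e_1\mapsto\dots\mapsto e_{D-1}\mapsto0$ on $\mathbb C^D$. A *$\lambda$-block* is an operator on a finite-dimensional Hilbert space that is similar to $\lambda+J_q$ for some $q\ge1$. Every matrix with spectrum $\{\lambda\}$ is a limit of $\lambda$-blocks: put it in lower triangular form and make the subdiagonal entries nonzero.

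Let $t=\lambda+n$ be a $\lambda$-block of dimension $q$ with cyclic vector $e$. Define $R$ by $Rn^{q-1}e=e$ and $Rn^ie=0$ for $i<q-1$. For $\varepsilon>0$,
$$t_{D,\varepsilon}:=t\otimes1+\varepsilon R\otimes J_D\ \text{ is a $\lambda$-block, and }\ (t_{D,\varepsilon}-\lambda)^q=\varepsilon\,1\otimes J_D. \tag{2.1}$$
Indeed, in the basis $n^ie\otimes e_j$, the operator $t_{D,\varepsilon}-\lambda$ is a weighted shift in which every $q$th weight is $\varepsilon$ and the others are $1$.

### Approximate direct summands

Let $K\subset H$ be finite-dimensional, $c\in B(K)$ and $S\in B(H)$. Put
$$d(S,c)=\max\{\|(S-c)|_K\|,\ \|(S^*-c^*)|_K\|\}.$$
This satisfies the triangle inequality along nested spaces, and $d(S\otimes1,c\otimes1)=d(S,c)$. If $S^\perp$ denotes the compression of $S$ to $K^\perp$, then
$$\|S-c\oplus S^\perp\|\le2d(S,c). \tag{2.2}$$
Telescoping and the resolvent identity give
$$d(S^j,c^j)\le d(S,c)\sum_{i=0}^{j-1}\|S^{j-1-i}\|\,\|c^i\|, \tag{2.3}$$
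$$d\big((S-\beta)^{-1},(c-\beta)^{-1}\big)\le d(S,c)\,\|(S-\beta)^{-1}\|\,\|(c-\beta)^{-1}\|. \tag{2.4}$$

### Settings

Replacing $a_j$ by $\sup_{i\ge j}a_i$, we assume that the sequence in Theorem A is nonincreasing. The *outer boundary* of a compact set is the boundary of the unbounded component of its complement.

A *setting* $(Y,\lambda,M,\mathcal F)$ consists of:

- a compact connected set $Y\subset\overline{\mathbb D}$ and a point $\lambda\in Y\cap\mathbb D$;
- a number $M>0$;
- a finite set $\mathcal F$ of functions $f$ with $\|f\|_Y<1$, each of which is a polynomial or a nonzero multiple of $(z-\beta)^{-1}$ with $\beta\notin Y$.

We require it to be of one of two types, each with its own seminorm on polynomials.

- **Type I:** $\lambda$ lies on the outer boundary of $Y$. Put $[p]=\|p\|_Y$.
- **Type II:** $\mathbb T\subset Y$ and $M>1$. Put $[p]=\|p\|_{\mathbb T}+\sum_ja_j|\hat p(j)|$.

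In both types, $\|p\|_Y\le[p]$ and $[gp]\le\|g\|_1[p]$ for polynomials $g,p$.

An operator $S$ is *admissible* if $\nu(S)<M$ and, for each $f\in\mathcal F$, the operator $f(S)$ is defined and $\|f(S)\|<1$. Finite direct sums preserve admissibility. So do sufficiently small perturbations, if the spectral radius is less than one.

A *collar* is a set $\Omega=\{z\in\mathbb D:\operatorname{dist}(z,Y)<\delta\}$, where $0<\delta<1$ is so small that $|f|<1$ on $\overline\Omega$ for all $f\in\mathcal F$. Collars are connected. Indeed, $Y$ is connected, and the nonempty convex sets $\mathbb D\cap\{|z-y|<\delta\}$, $y\in Y$, intersect whenever their centres are less than $\delta$ apart.

## 3. Moving the spectrum to one point

**Lemma 3.1.** *Let $\Omega\subset\mathbb D$ be open and connected, and let $\lambda\in\Omega$. Let $S\in B(H)$ have spectrum in $\Omega$, and let $K\subset H$ be nonzero and finite-dimensional. Let $\mathcal G$ be a finite set of rational functions without poles in $\Omega$.*

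*Then there are a compact set $E\subset\Omega$ and $\lambda$-blocks $s_i$, on spaces containing $K$, such that for all $f\in\mathcal G$ and $c\in B(K)$,*
$$\limsup_i\nu(s_i)\le\max\{\nu(S),\|z\|_E\},$$
$$\limsup_i\|f(s_i)\|\le\max\{\|f(S)\|,\|f\|_E\},\qquad \limsup_i d(f(s_i),c)\le d(f(S),c).$$

*Proof.* Choose a connected open set $G\supset\sigma(S)\cup\{\lambda\}$ with $E=\overline G\subset\Omega$. Let $B$ be multiplication by $z$ on the Bergman space $A^2(G;K)$ of square integrable holomorphic $K$-valued functions. For a basis $(v_l)$ of $K$, the Riesz calculus defines a bounded map
$$\Lambda:A^2(G;K)\to H,\qquad \Lambda\Big(\sum_l h_lv_l\Big)=\sum_l h_l(S)v_l.$$
It satisfies $\Lambda f(B)=f(S)\Lambda$ for every rational $f$ without poles in $\Omega$.

For $\varepsilon>0$ and $j\ge0$, put
$$\mathcal M_j=\{\Lambda h\oplus\varepsilon h:\ h\text{ vanishes to order at least $j$ at }\lambda\}.$$
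These subspaces of $H\oplus A^2(G;K)$ are closed, invariant under all the operators $f(S\oplus B)$, and of finite codimension in $\mathcal M_0$. Their intersection is zero because $G$ is connected.

Compression to $L=\mathcal M_0\ominus\mathcal M_j$ is multiplicative on these operators. Hence the compression $s$ of $S\oplus B$ satisfies $(s-\lambda)^j=0$, and $f(s)$ is the compression of $f(S)\oplus f(B)$. In particular,
$$\|f(s)\|\le\max\{\|f(S)\|,\|f\|_E\}$$
for all such $f$, including the powers of $z$.

For $v\in K$ we have $v\oplus\varepsilon v\in\mathcal M_0$. Take $\varepsilon$ small and then $j$ large. Then $P_L|_K$, and hence its isometric polar factor $V:K\to L$, is as close as we wish to the inclusion $v\mapsto v\oplus0$. Identify $K$ with $VK$. The identity
$$f(s)V-Vc=P_L\big(f(S\oplus B)V-Vc\big)$$
and its analogue for adjoints give the assertion about $d$. Finally, perturb each $s$ sufficiently slightly to make it a $\lambda$-block. ∎

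## 4. A Foguel operator over an annulus

Fix $0<\rho<1$ and put $\mathbb A=\{\rho\le|z|\le1\}$. Let $\mathcal H$ be the Hardy space of this annulus, with norm
$$\|g\|^2=\sum_{i\in\mathbb Z}|\hat g(i)|^2(1+\rho^{2i}).$$
Multiplication by $z$ is an operator $A$ with $\sigma(A)\subset\mathbb A$. It satisfies $\|f(A)\|\le\|f\|_{\mathbb A}$ for rational $f$ with poles off $\mathbb A$.

A prime denotes the dual space or the transposed operator. We identify operators $\mathcal H\to\mathcal H'$ with bounded bilinear forms. Integrals and $\|\cdot\|_2$ refer to normalized measure on $\mathbb T$. Define
$$\Gamma_j(g,h)=\int z^{-j}gh=\sum_{i+i'=j}\hat g(i)\hat h(i').$$
By the Cauchy–Schwarz inequality,
$$\|\Gamma_j\|\le\min\{1,\rho^{-j}\}. \tag{4.1}$$

**Lemma 4.1.** *Let $\Gamma$ belong to the closed linear span of the $\Gamma_j$, and let $\varepsilon>0$. There are an operator $F=\begin{pmatrix}A&0\\ *&A'\end{pmatrix}$ on $\mathcal H\oplus\mathcal H'$ and a polynomial $p$ such that*
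$$\sup_{j\ge1}\|F^j-(A\oplus A')^j\|<\varepsilon,\qquad
\left\|p(F)-\begin{pmatrix}0&0\\ \Gamma&0\end{pmatrix}\right\|<\varepsilon,\qquad [p]<\varepsilon,$$
*where $[p]$ is the seminorm of type II.*

*Proof.* We may assume that $\Gamma=\Gamma_0\psi(A)$ for a Laurent polynomial $\psi$. Take integers $m,L\ge1$, and put $N_k=4^kL$ and
$$\Theta(g,h)=\sum_{k=1}^m\hat g(N_k)\hat h(N_k).$$
For a polynomial $P$, let $\partial P$ be the lower left entry of $P\begin{pmatrix}A&0\\ \Theta&A'\end{pmatrix}$. Write $g_k=\sum_{i\le N_k}\hat g(i)z^i$. Since $\partial(z^{j+1})(g,h)=\sum_{i=0}^j\Theta(z^ig,z^{j-i}h)$, every polynomial $Q$ satisfies
$$\partial(zQ)(g,h)=\sum_{k=1}^m\int z^{-2N_k}Q\,g_kh_k. \tag{4.2}$$
Throughout the proof, $\|g\|,\|h\|\le1$.

*Step 1: the powers.* Take $Q=z^j$ in (4.2).

- The terms with $2N_k<j$ contribute at most $\rho/(1-\rho)$, by (4.1).
- At most one $k$ satisfies $j/2\le N_k<2j$, and it contributes at most $1$.
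- A term with $N_k\ge2j$ involves only frequencies of $g,h$ in $[N_k/2,N_k]$. These intervals are disjoint, so such terms contribute at most $1$ in total.

Therefore
$$\sup_j\|\partial(z^j)\|\le 2/(1-\rho). \tag{4.3}$$

*Step 2: a bounded polynomial.* We use the Rudin–Shapiro recursion, as in Fournier [7]. Put $\alpha=m^{-3/4}$, $Q_0=0$, $R_0=1$, and
$$Q_k=Q_{k-1}+\alpha z^{2N_k}R_{k-1},\qquad R_k=R_{k-1}-\alpha U_k,\qquad U_k=z^{-2N_k}Q_{k-1}.$$
On $\mathbb T$ we have $|Q_k|^2+|R_k|^2=(1+\alpha^2)^k<4$ for $k\le m$. Also $\|Q_m\|_1\le2^m$.

By induction, the frequencies of $Q_k-Q_{k-1}$ lie in $[\frac32N_k,2N_k]$, and those of $U_k$ lie in $[-2N_k,-\frac32N_k]$. Consequently
$$z^{-2N_k}Q_m=\alpha+U_k-\alpha^2\sum_{l<k}U_l+V_k, \tag{4.4}$$
where $V_k=z^{-2N_k}(Q_m-Q_k)$ has only frequencies at least $4N_k$.

*Step 3: its corner.* We claim that
$$\|\partial(zQ_m)-m^{1/4}\Gamma_0\|\le6+6m\rho^L. \tag{4.5}$$
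Suppose first that all frequencies of $g$ and $h$ exceed $-L$. Insert (4.4) into (4.2).

The terms $V_k$ contribute zero. The constant terms contribute exactly $m\alpha\int gh=m^{1/4}\Gamma_0(g,h)$. The integral $\int U_kg_kh_k$ involves only frequencies of $g,h$ in $[N_k/2,N_k]$. Since $|U_k|\le2$, these integrals contribute at most $2$ in total.

In $\int U_lg_kh_k$, a pair of frequencies $i,i'>-L$ contributes only if $i+i'\in[\frac32N_l,2N_l]$. The larger of the two then lies in $[\frac34N_l,3N_l)$. Let $E_l$ be the Fourier projection onto this interval. Then
$$\Big|\int U_lg_kh_k\Big|
=\Big|\int U_l(E_lg_k)h_k+\int U_l(g_k-E_lg_k)E_lh_k\Big|
\le2\|E_lg\|_2+2\|E_lh\|_2.$$
The intervals are disjoint, so the sum over $l$ is at most $4\sqrt m$. The total contribution of these terms is at most $\alpha^2m\cdot4\sqrt m=4$. This gives the bound $6$ for such $g,h$.

In general, the parts of $g,h$ with frequencies at most $-L$ have $L^2(\mathbb T)$-norm at most $\rho^L$. By (4.2), the form in (4.5) is bounded by $3m$ for the $L^2(\mathbb T)$-norm. This proves (4.5).

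*Step 4: rescaling.* Put
$$F_m=\begin{pmatrix}A&0\\ m^{-1/8}\Theta&A'\end{pmatrix},\qquad p_m=m^{-1/8}zQ_m\psi.$$
The lowest frequency of $p_m$ tends to infinity with $L$, while $\|p_m\|_1\le2^m\|\psi\|_1$. We can therefore choose $L=L(m)$ so that $p_m$ is a polynomial, $\sum_ja_j|\hat p_m(j)|<1/m$, and $6m\rho^L<1$. Then $[p_m]\to0$.

By (4.3), $\sup_j\|F_m^j-(A\oplus A')^j\|\to0$. By (4.5) and $|Q_m|\le2$,
$$(m^{-1/8}zQ_m)(F_m)\to\begin{pmatrix}0&0\\ \Gamma_0&0\end{pmatrix}.$$
Multiplying on the right by $\psi(F_m)$, which tends to $\psi(A)\oplus\psi(A')$, completes the proof. ∎

## 5. The doubling lemma

**Lemma 5.1.** *Fix a setting $(Y,\lambda,M,\mathcal F)$. Let $t$ be an admissible $\lambda$-block on $K$, and let $\gamma>0$. There are an admissible $\lambda$-block $s$, on a space containing $K\otimes\mathbb C^2$, and a polynomial $p$ such that*
$$[p]<1,\quad \|p(s)\|<2,\quad d(s,t\otimes1)<\gamma,\quad d(p(s),1\otimes J_2)<\gamma. \tag{5.1}$$

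*Proof for type I.* First, the functional $g\mapsto g'(\lambda)$ on polynomials is unbounded for $\|\cdot\|_Y$. To see this, take $\beta$ close to $\lambda$ in the unbounded component of $\mathbb C\setminus Y$, and join it to infinity by a simple polygonal path in that component. Off this path, a branch of $\sqrt{z-\beta}$ is a locally uniform limit of polynomials, by Runge's theorem. It has modulus at most $2$ on $Y$, and its derivative at $\lambda$ has modulus $\frac12|\lambda-\beta|^{-1/2}$.

It follows that every finite Taylor jet at $\lambda$ with zero constant term is attained by polynomials that are arbitrarily small on $Y$. Otherwise, Hahn–Banach would give a functional $\sum_{j=1}^mc_jp^{(j)}(\lambda)$, with $c_m\ne0$, that is $\|\cdot\|_Y$-bounded on polynomials vanishing at $\lambda$. Applying it to $(z-\lambda)^{m-1}(g-g(\lambda))$ would bound $g'(\lambda)$.

Now let $q=\dim K$, and take $s=t_{2,\varepsilon}$ with $\varepsilon$ small. Choose
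$$p\equiv\varepsilon^{-1}(z-\lambda)^q\pmod{(z-\lambda)^{2q}}$$
with $\|p\|_Y<1$. By (2.1), $p(s)=1\otimes J_2$.

*Proof for type II.* Take a collar $\Omega$ of width $\delta$, and fix $1-\delta<\rho<\omega<1$. By Lemma 3.1, there are admissible $\omega$-blocks $\tilde t$ with $d(\tilde t,t)$ arbitrarily small. By the triangle inequality, it suffices to obtain (5.1) for $\tilde t$. We may thus assume that $t$ is an admissible $\omega$-block, of dimension $q$ and with cyclic vector $e$.

Each $g\in\mathcal H$ has a unique decomposition $g=g_0+(z-\omega)^qg_1$, where $g_0$ is a polynomial of degree less than $q$ and $g_1\in\mathcal H$. For $\varepsilon>0$, the map
$$W_1g=g(t)e\oplus\varepsilon g_1$$
is an isomorphism of $\mathcal H$ onto $K\oplus\mathcal H$, and
$$T_1:=W_1AW_1^{-1}=\begin{pmatrix}t&0\\ \varepsilon b&A\end{pmatrix}.$$
Here $b$ sends $g_0(t)e$ to the constant function $\hat g_0(q-1)$, so it does not depend on $\varepsilon$. We have
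$$\sup_j\|T_1^j-(t\oplus A)^j\|\le\varepsilon\|b\|\sum_{i\ge0}\|t^i\|.$$
The operator $t\oplus A$ is admissible. Hence, for small $\varepsilon$, so is $T_1$, and $d(T_1,t)<\gamma$.

Apply the same construction to the transpose $t'$, with a cyclic vector $e'\in K'$, and transpose the result. This gives an isomorphism $W_2:\mathcal H'\to K\oplus\mathcal H'$ such that $T_2=W_2A'W_2^{-1}$ is admissible, $d(T_2,t)<\gamma$, and
$$\big(W_2^{-1}(v\oplus0)\big)(h)=e'(h(t)v).$$
Fix $W_1$ and $W_2$. The form $\Gamma=W_2^{-1}(1_K\oplus0)W_1$ is
$$\Gamma(g,h)=e'\big((gh)(t)e\big)=\sum_{j\in\mathbb Z}e'(t^je)\,\Gamma_j(g,h).$$
The series converges in norm by (4.1), because $\|t^j\|=O((1+|j|)^q\omega^j)$ and $\rho<\omega<1$.

Apply Lemma 4.1 to $\Gamma$, and conjugate $F$ by $W_1\oplus W_2$. The resulting operator $S$ has spectrum in $\mathbb A$. The three quantities
$$\sup_j\|S^j-(T_1\oplus T_2)^j\|,\qquad \|p(S)-(1_K\otimes J_2)\oplus0\|,\qquad [p]$$
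can be made arbitrarily small. So we may take $S$ to be admissible and to satisfy (5.1).

These strict inequalities persist for $rS$ when $r<1$ is close enough to $1$, and then $\sigma(rS)\subset\Omega$. Apply Lemma 3.1 to $rS$, the point $\lambda$, the subspace $K\otimes\mathbb C^2$ and the set $\mathcal F\cup\{z,p\}$. Since $M>1$ and $|p|<1$ on $\mathbb D$, this gives the required $\lambda$-block. ∎

## 6. Realizing nilpotents by small polynomials

**Lemma 6.1** ([5]). *Let $n$ act on a finite-dimensional space $K$, with $n^q=0$. Let $u_-,u_+\in\mathbb C$ and $\tau>0$. There are $D\ge2q+2$ and numbers $u_0,\dots,u_{D-1}$, with $u_0=u_-$, $u_{D-1}=u_+$ and $|u_j|\le\tau$ otherwise, such that*
$$y:=n\otimes\operatorname{diag}(u_j)+\tau\,1\otimes J_D=G(1\otimes J_D)G^{-1}$$
*for an invertible $D\times D$ matrix $G$ with entries in $\mathbb C[n]$.*

*Proof.* Start with the list $u_-,u_+$. For $k=1,\dots,q-1$ in turn, let $\sigma$ be the sum of the $k$th powers of the current list. Adjoin $m$ copies of each of the $k$ roots of $u^k=-\sigma/(km)$, with $m$ so large that the roots have modulus at most $\tau$. This cancels the $k$th power sum and leaves the earlier ones unchanged. Adjoin zeros until $D\ge2q+2$, and put $u_-,u_+$ at the ends.

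By Newton's identities, the elementary symmetric functions of orders $1,\dots,q-1$ vanish. Over the ring $\mathbb C[n]$, the triangular matrix $y$ therefore has characteristic polynomial $\prod_j(w-u_jn)=w^D$. Thus $y^D=0$.

The matrix $G$ with columns $y^je_0$, $0\le j<D$, is triangular with diagonal entries $\tau^j$. It satisfies $yG=G(1\otimes J_D)$. ∎

**Proposition 6.2.** *Fix a setting $(Y,\lambda,M,\mathcal F)$ with $M\ge1$. Let $x$ be an admissible matrix on $K$ with spectrum in a collar, and let $n$ be a nilpotent commuting with $x$. For every $\gamma>0$ there are an admissible $\lambda$-block $s$, on a space containing $K$, and a polynomial $p$ such that*
$$d(s,x)<\gamma,\qquad [p]<\gamma,\qquad \|p(s)-n\oplus0\|<\gamma.$$

*Proof.* The idea is to produce a long Jordan chain of very small norm and then enlarge it by a similarity. The similarity is fixed before any approximation is made.

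*Step 1: the similarity.* Apply Lemma 6.1 with $u_-=1$, $u_+=0$ and $\tau$ so small that $\|y-n\oplus0\|<\gamma/2$. Here $K$ is identified with $K\otimes e_0$.

On $\mathcal E=(\mathbb C^2)^{\otimes(D-1)}$, let $Z_l$ be $J_2$ acting in the $l$th factor. Put $Z=\sum_lZ_l$ and $\kappa=\gamma/(4D)$. Since $Z^D=0\ne Z^{D-1}$, the matrix $\kappa Z$ is similar to $J_D\oplus Z_0$, where $Z_0$ is nilpotent and $\|Z_0\|<\gamma/2$.

Regard $\mathbb C^D$ as a subspace of $\mathcal E$, and compose the two similarities. We obtain an invertible operator $G$ on $K\otimes\mathcal E$, commuting with $x\otimes1$, such that
$$\|G(1\otimes\kappa Z)G^{-1}-n\oplus0\|<\gamma/2. \tag{6.1}$$

*Step 2: the chain.* Lemma 3.1 gives $\lambda$-blocks $t_i$ with $d(t_i,x)\to0$, $\limsup\nu(t_i)<M$, and $\limsup\|f(t_i)\|<1$ for $f\in\mathcal F$. Choose $\theta<1$ so close to $1$ that $(Y,\lambda,\theta M,\theta^{-1}\mathcal F)$ is a setting in which $t_i$ is admissible for all large $i$.

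Starting from $t_i$, apply Lemma 5.1 successively $D-1$ times in this setting. After each application, adjoin half of the resulting polynomial to the set of test functions. Choose each tolerance small in terms of $i$ and of the polynomials already obtained.

By (2.3) and the triangle inequality, we get $\lambda$-blocks $s_i$ on spaces containing $K\otimes\mathcal E$, and polynomials $p_{i,l}$, such that
$$[p_{i,l}]<1,\quad\|p_{i,l}(s_i)\|<2,\quad d(s_i,x\otimes1)\to0,\quad d(p_{i,l}(s_i),1\otimes Z_l)\to0.$$
Moreover, $\nu(s_i)<\theta M$ and $\|f(s_i)\|<\theta$ for $f\in\mathcal F$. The polynomials $p_i=\kappa\sum_lp_{i,l}$ therefore satisfy
$$[p_i]<\gamma,\qquad\|p_i(s_i)\|<\gamma/2,\qquad d(p_i(s_i),1\otimes\kappa Z)\to0. \tag{6.2}$$

*Step 3: conjugation.* Let $\tilde s_i=(G\oplus1)s_i(G\oplus1)^{-1}$. This is again a $\lambda$-block. By (2.2), (6.1) and (6.2),
$$\limsup_i\|p_i(\tilde s_i)-n\oplus0\|\le\gamma/2.$$

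It remains to check admissibility. If $c$ commutes with $G$, then (2.2) gives
$$\|(G\oplus1)S(G\oplus1)^{-1}-S\|\le C_G\,d(S,c), \tag{6.3}$$
where $C_G$ depends only on $G$. By (2.3) and (2.4), $d(f(s_i),f(x)\otimes1)\to0$ for $f\in\mathcal F$. Since $x$ has spectral radius less than one, we also have
$$\sup_jd(s_i^j,x^j\otimes1)\le M\,d(s_i,x\otimes1)\sum_{l\ge0}\|x^l\|\longrightarrow0.$$
Thus (6.3) gives $\|f(\tilde s_i)-f(s_i)\|\to0$ and $\sup_j\|\tilde s_i^{\,j}-s_i^j\|\to0$. Since $\theta<1$, the block $\tilde s_i$ is admissible for large $i$. Also $d(\tilde s_i,x)\to0$. Take $s=\tilde s_i$ and $p=p_i$ with $i$ large. ∎

## 7. The two inductive steps

For a $\lambda$-block $t=\lambda+n$, define
$$I(t)=n^2\mathbb C[n],\qquad \Phi_t(v,w)=\max\{|\langle Bv,w\rangle|:B\in I(t),\ \|B\|\le1\}.$$
The function $\Phi_t$ is continuous. By finite dimensionality, there is a bounded set $\mathcal B_t$ of polynomials of bounded degree such that every element of the unit ball of $I(t)$ equals $n^2g(n)$ for some $g\in\mathcal B_t$.

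If $\|B\|\le1$ and $\operatorname{dist}(B,I(s))\le\gamma/2$, then normalizing an approximant gives
$$\Phi_s(v,w)\ge|\langle Bv,w\rangle|-\gamma\|v\|\|w\|. \tag{7.1}$$

**Lemma 7.1** ([5]). *Let $t$ be a $\lambda$-block on $K$, and let $\gamma>0$. For some $D\ge2$ there are $\lambda$-blocks $s$ on $K\otimes\mathbb C^D$, arbitrarily close to $t\otimes1$, such that for all $v=(v_j)$ and $w=(w_j)$:*

1. *$\Phi_s(v,w)\ge\Phi_t(v_0,w_0)+\Phi_t(v_{D-1},w_{D-1})-\gamma\|v\|\|w\|$;*
2. *$\Phi_s(v,w)>0$ if $v_0\ne0$ and $w_{D-1}\ne0$.*

*Proof.* Let $q=\dim K$ and $n=t-\lambda$. Apply Lemma 6.1 with $u_\pm=\pm1$, and put $s=Gt_{D,\varepsilon}G^{-1}$ and $N=s-\lambda$. Then $N^q=\varepsilon y$, and $s\to t\otimes1$ as $\varepsilon\to0$.

Let $B_\pm=n^2g_\pm(n)$ have norm at most one, with $g_\pm\in\mathcal B_t$. Consider
$$\tfrac12g_-(N)(y^2-Ny)+\tfrac12g_+(N)(y^2+Ny)\in I(s).$$
Replacing $N$ by $n\otimes1$ and $y$ by $n\otimes\operatorname{diag}(-1,0,\dots,0,1)$ turns this expression into $B_-\oplus0\oplus\dots\oplus0\oplus B_+$. The error is at most $\gamma/2$ once $\tau$ and $\|s-t\otimes1\|$ are below a bound depending only on $t$ and $\gamma$. Choose $B_\pm$ to attain the two maxima with nonnegative inner products. Then (7.1) gives (1).

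For (2), put $\mathcal R_j=\operatorname{ran}N^j=\ker N^{qD-j}$. If $v\in\mathcal R_j\setminus\mathcal R_{j+1}$, then $I(s)v=\mathcal R_{j+2}$. Since $n^q=0$, the first row and the last column of $y^q$ vanish. Hence $v_0\ne0$ implies $v\notin\operatorname{ran}y^q=\mathcal R_{q^2}$, and so
$$I(s)v\supset\mathcal R_{q^2+1}\supset\mathcal R_{qD-q^2}=\ker y^q\supset K\otimes e_{D-1}.$$
This proves (2). ∎

The second step inserts approximate eigenvalues, moves the eigenvalue of the block, and supplies small polynomials.

**Lemma 7.2.** *Fix a setting $(Y,\lambda,M,\mathcal F)$ with $M\ge1$, a collar $\Omega$, and $0<\gamma<1$. Let $t$ be an admissible $\omega$-block on $K$, where $\omega\in\Omega$. Let $\Delta$ be a diagonal matrix with entries in $\Omega$.*

*There are an admissible $\lambda$-block $s$ with $d(s,t\oplus\Delta)<\gamma$, and a finite set $\mathcal P$ of polynomials, such that:*

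1. *$\Phi_s(v,w)\ge\Phi_t(P_Kv,P_Kw)-\gamma\|v\|\|w\|$ for all $v,w$;*
2. *$[P]<\gamma$ and $\|P(s)\|<2$ for all $P\in\mathcal P$;*
3. *for each $B$ in the unit ball of $I(t)$, some $P\in\mathcal P$ satisfies $\|P(s)-B\oplus0\|<\gamma$.*

*Proof.* Put $n=t-\omega$. Apply Proposition 6.2 to $t\oplus\Delta$ and $n\oplus0$, with a small tolerance $\varepsilon$, obtaining $s$ and $p$. Let $B=n^2g(n)$ with $g\in\mathcal B_t$. The implied constants below depend only on $t$ and $M$.

Since $|p(\lambda)|<\varepsilon$, the operator $N=p(s)-p(\lambda)$ is within $2\varepsilon$ of $n\oplus0$. It belongs to $(s-\lambda)\mathbb C[s]$. Thus $N^2g(N)\in I(s)$ is within $O(\varepsilon)$ of $B\oplus0$, and (7.1) gives (1).

Next put $P_B(z)=(z-\omega)g(z-\omega)p(z)$. Then $[P_B]=O(\varepsilon)$. From $d(s,t)<\varepsilon$, $\|p(s)-n\oplus0\|<\varepsilon$ and (2.3), we get $\|P_B(s)-B\oplus0\|=O(\varepsilon)$. Let $\mathcal P$ consist of the $P_B$, with $B$ ranging over a finite $\gamma/2$-net of the unit ball of $I(t)$. For small $\varepsilon$, this gives (2) and (3). ∎

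## 8. Proof of the theorems

Let $X\subset\overline{\mathbb D}$ be nonempty, compact and connected. If $\mathbb T\subset X$, let $M>1$ and $(a_j)$ be as in Theorem A. Otherwise put $M=1$.

### The eigenvalues

Suppose first that $\mathbb T\not\subset X$ and $X\cap\mathbb D\ne\emptyset$. The unbounded component of $\mathbb C\setminus X$ meets $\mathbb D$ but does not contain it. So the outer boundary of $X$ contains a point $\zeta\in\mathbb D$. Put $\lambda_k=\zeta$ for all $k$.

In the remaining cases, choose $\zeta\in X\cap\mathbb T$. Put $\lambda_k=r_k\zeta$, where $0<r_0=r_1<r_2=r_3<\cdots$ and $r_k\to1$.

In all cases, the connected compact sets $X_k=X\cup[\lambda_k,\zeta]$ decrease to $X$, and $\lambda_{k+1}\in X_k\cap\mathbb D$. If $\mathbb T\not\subset X$, then $\lambda_{k+1}$ lies on the outer boundary of $X_k$. The settings below are therefore of type I when $\mathbb T\not\subset X$, and of type II otherwise.

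### The induction

We construct $\lambda_k$-blocks $t_k$ on increasing spaces $K_k$, and increasing finite sets $\mathcal F_k$, such that
$$\nu(t_k)<M,\qquad \|f\|_{X_k}<1,\qquad \|f(t_k)\|<1\quad(f\in\mathcal F_k). \tag{8.1}$$
Start with $K_0=\mathbb C$, $t_0=\lambda_0$ and $\mathcal F_0=\emptyset$. If $X=\mathbb T$, take instead $r_0>1/M$ and $\mathcal F_0=\{1/(Mz)\}$.

The passage from $k$ to $k+1$ uses a tolerance $\gamma_k>0$. We require $\gamma_0=1/2$ and $\gamma_k\le\gamma_{k-1}/2$.

**Even $k$.** If $k\ge2$, first choose $m_k$ with $\|t_k^{m_k}\|\le2^{-k}$. The preceding step has produced a finite set $\mathcal P_{k-1}$. Using (2.3), take $\gamma_k$ so small that $\|S\|\le M$ and $d(S,t_k)\le2\gamma_k$ imply
$$d(P(S),P(t_k))\le2^{-k}\qquad\text{for }P\in\mathcal P_{k-1}\cup\{z^{m_k}\}. \tag{8.2}$$

Apply Lemma 7.1 with tolerance $\gamma_k$. Choose $t_{k+1}$ within $\gamma_k$ of $t_k\otimes1$, and close enough to preserve (8.1) with $\mathcal F_{k+1}=\mathcal F_k$. Embed $K_k$ in $K_{k+1}$ by
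$$v\mapsto v\otimes(e_0+e_{D-1})/\sqrt2.$$

Every vector of $K_{k+1}$ within $1/2$ of the unit sphere of $K_k$ has nonzero first and last components. By Lemma 7.1(2) and compactness, $\Phi_{t_{k+1}}$ has a positive minimum $\mu_k$ on pairs of such vectors.

**Odd $k$.** Take $\gamma_k\le\mu_{k-1}/8$, and work in the setting $(X_k,\lambda_{k+1},M,\mathcal F_k)$. Choose a diagonal matrix $\Delta_k$ with entries in a collar, such that every point of $X$ is within $2^{-k}$ of an entry. Lemma 7.2, with tolerance $\gamma_k$, gives $t_{k+1}$ and a finite set $\mathcal P_k$.

Put
$$E_k=\{\beta\in\overline{\mathbb D}:\operatorname{dist}(\beta,X_{k+1})\ge1/k\}.$$
Choose $C_k>k$ larger than $\|(t_{k+1}-\beta)^{-1}\|$ for all $\beta\in E_k$. Form $\mathcal F_{k+1}$ by adjoining to $\mathcal F_k$:

- the polynomials $P/2$, for $P\in\mathcal P_k$;
- the functions $1/(C_k(z-\beta))$, for $\beta$ in a finite $(2C_k)^{-1}$-net of $E_k$.

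This preserves (8.1).

### The limit operator

Let $H$ be the completion of $\bigcup_kK_k$. It is separable and infinite-dimensional.

We have $d(t_{k+1},t_k)\le\gamma_k$ and $\|t_k\|<M$. Hence the operators $t_k\oplus0$ and their adjoints converge strongly to an operator $T$ and its adjoint, and
$$d(T,t_k)\le2\gamma_k.$$
Passing to the limit in (8.1) gives $\nu(T)\le M$ and
$$\|P(T)\|\le2\qquad(P\in\mathcal P_k,\ k\text{ odd}). \tag{8.3}$$

By (8.2), for even $k\ge2$, both $T^{m_k}$ and $T^{*m_k}$ have norm at most $2^{1-k}$ on $K_k$. Power boundedness now shows that $T^j\to0$ and $T^{*j}\to0$ strongly.

### The spectrum

For odd $k$ we have $d(T,\Delta_k)\le2\gamma_k$. Every point of $X$ is therefore an approximate eigenvalue of $T$.

Let $\beta$ belong to the chosen net of $E_k$. For $j>k$, the operator $t_j-\beta$ and its adjoint are bounded below by $1/C_k$. The same holds for $T-\beta$ and its adjoint, so $\|(T-\beta)^{-1}\|\le C_k$. Hence $E_k\cap\sigma(T)=\emptyset$.

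The sets $E_k$ exhaust $\overline{\mathbb D}\setminus X$, and $T$ is power bounded. Thus $\sigma(T)=X$. When $X=\mathbb T$, the same argument applied to $\mathcal F_0$ gives $\|T^{-1}\|\le M$.

### The weak orbits

Fix an even $b$ and unit vectors $\xi_0,\eta_0\in K_b$. We claim that for all $k>b$ and $v,w\in K_k$,
$$\Phi_{t_k}(v,w)\ge\mu_b\big(1-4\|v-\xi_0\|^2-4\|w-\eta_0\|^2\big)-\Big(\sum_{j=b+1}^{k-1}\gamma_j\Big)\|v\|\|w\|. \tag{8.4}$$

For $k=b+1$, this follows from the definition of $\mu_b$, because the right side is negative if either distance exceeds $1/2$.

An odd step preserves (8.4) by Lemma 7.2(1), since projection onto $K_k$ does not increase norms or the distances to $\xi_0,\eta_0$.

For an even step, apply (8.4) to $(\sqrt2v_0,\sqrt2w_0)$ and to $(\sqrt2v_{D-1},\sqrt2w_{D-1})$, and average the two inequalities. The embedding gives
$$\tfrac12\|\sqrt2v_0-\xi_0\|^2+\tfrac12\|\sqrt2v_{D-1}-\xi_0\|^2\le\|v-\xi_0\|^2,$$
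and likewise for $w$. Also $\|v_0\|\|w_0\|+\|v_{D-1}\|\|w_{D-1}\|\le\|v\|\|w\|$. Lemma 7.1(1) now gives (8.4) at level $k+1$. This proves the claim.

Let $\xi,\eta\in H$ be arbitrary unit vectors. Choose an even $b$ and unit vectors $\xi_0,\eta_0\in K_b$ within $1/4$ of $\xi,\eta$, respectively. Let $v_k,w_k$ be the projections of $\xi,\eta$ onto $K_k$. Since $\sum_{j>b}\gamma_j\le\mu_b/4$, inequality (8.4) gives
$$\Phi_{t_k}(v_k,w_k)\ge\mu_b/4\qquad(k>b).$$
For odd $k>b$, Lemma 7.2(3) and (8.2) provide $P_k\in\mathcal P_k$ with
$$|\langle P_k(T)v_k,w_k\rangle|\ge\mu_b/4-\gamma_k-2^{-k-1}.$$
We have $v_k\to\xi$, $w_k\to\eta$ and, by (8.3), $\|P_k(T)\|\le2$. Therefore, along odd $k$,
$$\liminf_k|\langle P_k(T)\xi,\eta\rangle|\ge\mu_b/4>0,\qquad\text{while}\qquad [P_k]\to0. \tag{8.5}$$
In particular, no nonzero vector is orthogonal to the orbit of a nonzero vector. So $T$ is transitive.

### Conclusion

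*Proof of Theorem A.* Part (1) and the bound on $T^{-1}$ were proved above. The distance to a unitary follows from the polar decomposition.

If either assertion in (2) failed for some nonzero $\xi,\eta$, there would be a constant $C$ with $|\langle p(T)\xi,\eta\rangle|\le C[p]$ for all polynomials $p$. This contradicts (8.5). ∎

*Proof of Theorem B.* A disconnected spectrum gives a nontrivial Riesz projection. A power bounded operator has spectrum in $\overline{\mathbb D}$. By [1], a polynomially bounded operator whose spectrum contains $\mathbb T$ is not transitive. This proves all the necessity statements.

The construction gives sufficiency in (b). It gives sufficiency in (c) because $M=1$ when $\mathbb T\not\subset X$, and contractions are polynomially bounded. Sufficiency in (a) follows by scaling $X$ into $\mathbb D$. ∎

## References

1. C. Ambrozie and V. Müller, *Invariant subspaces for polynomially bounded operators*, J. Funct. Anal. 213 (2004), 321–345.
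2. C. Badea, F. Calderaro, W. Noor and L. Viana Reis, *Invariant convex sets for operators without non-trivial invariant subspaces*, arXiv:2612.15738.
3. S. Brown, B. Chevreau and C. Pearcy, *On the structure of contraction operators. II*, J. Funct. Anal. 76 (1988), 30–55.
4. B. Chen, G. Cheng, X. Fang and S. Hou, *A construction of Bergman invariant subspaces with infinite-dimensional gaps*, arXiv:2612.05976.
5. Claude (Anthropic), preprint giving a counterexample to the invariant subspace problem on Hilbert space, December 2026.
6. S. R. Foguel, *A counterexample to a problem of Sz.-Nagy*, Proc. Amer. Math. Soc. 15 (1964), 788–790; A. Lebow, *A power-bounded operator that is not polynomially bounded*, Michigan Math. J. 15 (1968), 397–399.
7. J. J. F. Fournier, *An interpolation problem for coefficients of $H^\infty$ functions*, Proc. Amer. Math. Soc. 42 (1974), 402–408.
8. D. Mathur and D. Gupta, *Quasinilpotent counterexamples to the invariant subspace problem on reflexive $L^p$ spaces*, arXiv:2612.12033.
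9. V. Müller, *Power bounded operators and supercyclic vectors*, Proc. Amer. Math. Soc. 131 (2003), 3807–3812.
10. V. Müller and Yu. Tomilov, *Joint numerical ranges and compressions of powers of operators*, arXiv:1711.07931.
11. V. Müller and Yu. Tomilov, *Invariant subspaces for operators with spectrum containing the boundary of the numerical range*, arXiv:2606.22715.
12. *Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces*, arXiv:2612.11974.
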